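\documentclass[12pt]{amsart}
\usepackage{amssymb, amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\VV}{\mathbb V}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\D}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\G}{\mathcal G}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\R}{\mathcal R}
\newcommand{\Se}{\mathcal S}
\newcommand{\T}{\mathcal T}
\newcommand{\V}{\mathcal V}
\newcommand{\ga}{\gamma}
\newcommand{\La}{\Lambda}
\newcommand{\oi}{{\textstyle\oint}\,}

\title{The Cohomology Algebra of the Pure Spinor Superstring}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The ten-dimensional superstring has two covariant BRST complexes, the
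Ramond-Neveu-Schwarz (RNS) complex and the pure spinor complex of
Berkovits. We prove that they are equivalent together with their
operator products. It follows that the two theories have the same
Lian-Zuckerman algebra, and the same tree-level amplitudes for any
number of external states of any mass and spin. The main step is a
free field resolution of the chiral differential operators on the cone
of pure spinors.
\end{abstract}

\maketitle

\section{Introduction}

The BRST cohomology of a string background is more than a list of
states. Lian and Zuckerman \cite{LZ2} showed that it carries a product
and a bracket, which describe the simplest interactions of these
states. For the semi-infinite Weil complex of the Virasoro algebra,
the states were counted by Feigin-Frenkel \cite{FF}, and the algebra
they form was determined by Linshaw \cite{L}. We study the passage
from states to interactions for the superstring.

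Here there are two complexes. The RNS complex is built from the
super-Virasoro algebra, and its spectrum was computed in
\cite{LZ1}\cite{FK}. Its states occur in infinitely many copies,
called pictures. Following \cite{B3}, we assemble the pictures into
one differential vertex algebra $\R$. The pure spinor complex
\cite{B1} resembles a Weil complex. It consists of a $bc$-system, a
$\beta\ga$-system and ten bosons, and the leading term of its
differential is the Koszul differential. However, the
$\beta\ga$-system takes values in the cone $X$ of pure spinors, so it
is a sheaf $\D$. Global sections give a differential vertex algebra
$\cC$, in which tree amplitudes are computed.
Aisaka-Arroyo-Berkovits-Nekrasov \cite{AABN} argued that the full state
space must also contain \v{C}ech cochains up to degree three. This
gives a complex $\cP\supset\cC$, which is not closed under products.

It has been expected since \cite{B1} that the two theories are the
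same. Arguments for the equality of the spectra appear in
\cite{B2}\cite{AABN}\cite{BJ}, and tree amplitudes of massless states
with at most four fermions were matched in \cite{BV}. The closest
earlier work is that of Berkovits \cite{B3}\cite{B4}\cite{B5}, who
relates the BRST operators by changes of variables and similarity
transformations, and argues from this that the amplitudes agree. Such
changes of variables invert a component of the pure spinor. On the
resulting chart the identity is exact, and all cohomology vanishes. To
our knowledge, they have not been turned into maps between the
complexes which define the two theories.

We construct such maps. They pass through an algebra $\T$, obtained by
adjoining a Koszul complex to $\R$ and twisting the differential. The
field content of $\T$ and the form of its differential come from
\cite{B4}\cite{B5}, as does the twisting of the fermions in Lemma
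\ref{local}, and we claim no novelty for them. The new point is that
one homogeneous part of this differential resolves $\D$ on all of $X$,
and has exactly the part of $H^*(X,\D)$ in degrees at most three as its
global cohomology. The possibility of a model with sixteen
$\beta\ga$-pairs was suggested, on the basis of a character formula,
in \cite{ELS}.

Section 2 describes the vertex algebras involved. In Section 3 we
define the three BRST complexes and compare $\T$ with $\R$. Section 4
contains the resolution, and Section 5 treats products and amplitudes.
Our results are the following.

\begin{thm}\label{main}
There are Lorentz equivariant homomorphisms of differential vertex
algebras
\begin{equation}\label{zigzag}
\cC\ \xleftarrow{\ \sim\ }\ \T_{\le0}\ \hookrightarrow\ \T\
\xleftarrow{\ \sim\ }\ \T_0\ \xrightarrow{\ \sim\ }\ \R,
\end{equation}
where $\sim$ denotes a quasi-isomorphism at every momentum. The
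inclusion $\T_{\le 0}\subset\T$ is quasi-isomorphic to the inclusion
$\cC\subset\cP$. For momenta in any even lattice, the resulting
isomorphism $H^*(\cP)\cong H^*(\T)\cong H^*(\R)$ identifies the
Lian-Zuckerman operations of $\T$ with those of $\R$.
\end{thm}

\begin{thm}\label{amp}
Under \eqref{zigzag}, every physical RNS state of nonzero momentum is
the image of a pure spinor vertex operator in $\cC$. For any $N\ge3$
such vertex operators, the pure spinor tree-level integrand and the RNS
tree-level integrand of their images differ by an exact form.
\end{thm}

Tree amplitudes are the periods of these integrands, so they agree for
all external states, bosonic or fermionic, massless or massive. We do
not treat loop amplitudes. Nor do we prove that $H^1(\cC)\to H^1(\cP)$
is injective. By Theorem \ref{amp}, a vertex operator in its kernel
would decouple from every tree amplitude.

\section{Vertex Algebras}

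All vertex algebras and brackets are super. We write
$a(z)=\sum a_{(n)}z^{-n-1}$, and juxtaposition denotes the Wick
product. The operator $\oi a=a_{(0)}$ is a derivation of all products,
and
$$[\oi a,\oi a']=\oi a_{(0)}a',\qquad \oi\partial a=0.$$
A {\it differential vertex algebra} is graded by conformal weight and
ghost number, and has an odd square-zero derivation of weight $0$ and
ghost number $1$. Parity need not equal ghost number mod $2$.

Let $G=Spin(10,\C)$, with Lie algebra $\mathfrak g$ and vector
representation $V$, whose weights are $\pm\epsilon_1,\dots,\pm\epsilon_5$.
Put $\omega=\frac12\sum\epsilon_a$. Let $S$ be the half-spin
representation with weights
$$-\omega,\qquad -\omega+\epsilon_a+\epsilon_b\ \ (a<b),\qquad \omega-\epsilon_a,$$
and let $\Gamma^m_{\alpha\beta}$ be the invariant symmetric map
$S\times S\to V$. The representation $Sym^3S$ is the sum of
irreducibles of dimensions $672$ and $144$. In particular, the Fierz
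identity $(\La\Gamma^m\La)\Gamma_m\La=0$ holds for $\La\in S$.

\subsection{Ghost systems}
Let $\Se$ be the $\beta\ga$-system with even generators
$\La^\alpha,\Omega_\alpha$, and let $\cE$ be the $bc$-system with odd
generators $\theta^\alpha,p_\alpha$, where
$$\Omega_\alpha(z)\La^\beta(w)\sim \delta_\alpha^\beta(z-w)^{-1},\qquad
p_\alpha(z)\theta^\beta(w)\sim \delta_\alpha^\beta(z-w)^{-1}.$$
The Virasoro element $L'=\Omega\partial\La-p\partial\theta$ has central
charge $0$, and gives $\La,\theta$ weight $0$. The {\it Koszul
differential} $\oi\La p$ sends $\theta\mapsto\La$ and $\Omega\mapsto-p$.
Its cohomology is $\C$, both on $\Se\otimes\cE$ and on the subalgebra
$\cO$ generated by $\La,\theta$. The same holds in any rank. We set
$Y=\Omega\partial\theta$, so that $(\oi\La p)Y=L'$.

The modes $\La^\alpha_{(-1)}$ make $\Se$ a free $\C[S]$-module.
Localization gives a sheaf of vertex algebras $U\mapsto\Se(U)$ on $S$.

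\subsection{Superspace}
Let $a^m(z)a^n(w)\sim\delta^{mn}(z-w)^{-2}$ be ten Heisenberg currents.
For $k\in V$, let $\pi_k$ be the Fock module generated by a vector
$e^k$ of momentum $k$, and put $\V=\bigoplus_k\pi_k$. The {\it level}
of a state of momentum $k$ is its weight minus $k^2/2$. The operator
products of $\V$ involve the powers $z^{k\cdot k'}$. They define an
ordinary vertex algebra when $k$ is restricted to an even lattice. Each
homomorphism below is the identity of $\V$ tensored with a homomorphism
of ordinary vertex algebras, so it respects these products for all
momenta.

Following Siegel \cite{Si}, put
$$d_\alpha=p_\alpha+(\Gamma^m\theta)_\alpha\big(a_m+\tfrac12\theta\Gamma_m\partial\theta\big),
\qquad \Pi_m=a_m+\theta\Gamma_m\partial\theta.$$
These are primary of weight one, and the $\Pi_m$ have the same operator
products among themselves as the $a_m$. Moreover,
\begin{equation}\label{siegel}
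\begin{gathered}
d_\alpha(z)d_\beta(w)\sim\frac{2\Gamma^m_{\alpha\beta}\Pi_m(w)}{z-w},\qquad
d_\alpha(z)\Pi_m(w)\sim\frac{2(\Gamma_m\partial\theta)_\alpha(w)}{z-w},\\
\tfrac12\Pi^2-d\,\partial\theta=\tfrac12a^2-p\,\partial\theta .
\end{gathered}
\end{equation}

\subsection{The pure spinor system}
Let $X=\{\lambda\in S\setminus 0\mid\lambda\Gamma^m\lambda=0\}$. It is
homogeneous under $G$, and is a $\C^*$-bundle over a projective variety
of dimension $10$. Its structure sheaf satisfies $H^i(X,\cO_X)=0$ for
$0<i<10$, by the Borel-Weil-Bott theorem.

A sheaf of {\it chiral differential operators} on $X$ is a
weight-graded sheaf of vertex algebras with weight zero part $\cO_X$,
which is locally a $\beta\ga$-system \cite{GMS}. The pure spinor system
$\D$ is such a sheaf. It has commuting global currents for
$\mathfrak g$ and for dilations, of levels $-3$ and $-4$, which act on
$\cO_X$ by the natural vector fields \cite{B1}\cite{N}. Levels are
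normalized so that ten free fermions have level $1$.

\begin{lem}\label{unique}
These properties determine $\D$, up to an isomorphism which is the
identity on functions and currents.
\end{lem}

\begin{proof}
A sheaf of chiral differential operators is determined by its vertex
algebroid, that is, by its part of weight at most one \cite{GMS}. Since
$X$ is homogeneous, the weight one part is locally spanned by elements
$f\partial g$ and $fj$, where $f,g$ are functions and $j$ is one of the
currents. The algebroid operations on these elements depend only on the
vector fields and the levels. One of the operations is the
nondegenerate pairing $u_{(1)}u'$, so the linear relations among the
elements are determined as well.
\end{proof}

\subsection{The RNS fermions and ghosts}
We use the bosonization of \cite{FMS}. Let
$\epsilon_1,\dots,\epsilon_5,\phi,\chi,\sigma$ be orthogonal vectors,
with $(\phi,\phi)=-1$ and the others of norm $1$. Let $\Xi$ be the
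integral lattice of vectors
$$v=\sum\mu_a\epsilon_a+r\phi+s\chi+t\sigma$$
such that $s,t\in\ZZ$, the numbers $\mu_a,r$ lie all in $\ZZ$ or all in
$\ZZ+\frac12$, and $\sum\mu_a-r\in2\ZZ$. The last condition is the GSO
projection. Let $\G$ be the lattice vertex algebra of $\Xi$, with the
conformal structure in which $e^v$ has weight
$$\tfrac12\textstyle\sum\mu_a^2-\tfrac12r(r+2)+\tfrac12s(s+1)+\tfrac12t(t-3).$$
We use four further gradings:
\begin{center}
{\it picture} $r-s$,\quad {\it ghost number} $s+t$,\quad
{\it charge} $2r+4t$,\quad {\it degree} $s-2r-3t$.
\end{center}
Thus ghost number is charge plus degree. The charge is measured by the
Heisenberg current $\mathbf n=4\sigma-2\phi$, of norm $12$.

Put $\eta=e^\chi$, $\xi=e^{-\chi}$, $c=e^\sigma$, $b=e^{-\sigma}$ and
$\ga=e^{\chi+\phi}$. Let $\psi^m$ be the free fermions spanned by the
$e^{\pm\epsilon_a}$, with $\psi^m(z)\psi^n(w)\sim\delta^{mn}(z-w)^{-1}$.
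The field $\ga$ is even and invertible, and commutes with itself and
with the $\psi^m$. Monomials with an even total number of factors
$\ga^{\pm1},\psi^m$ lie in $\G$. The currents $\psi^m\psi^n$ give an
action of $\hat{\mathfrak g}$ at level $1$. The fields $e^{\mu-\phi/2}$,
for $\mu$ a weight of $S$, span a copy of $S$. We choose a basis
$q_\alpha$ of it for which $\La^\alpha q_\alpha$ is invariant.

The {\it small space} $\G^{sm}_P$ is the kernel of $\oi\eta$ in picture
$P$. It is the GSO projected Fock space of $\psi,b,c$ and the
superconformal ghosts $\beta,\ga$ in that picture \cite{FMS}. It is of
Neveu-Schwarz type for $P\in\ZZ$ and of Ramond type otherwise. For
$P=-\frac12,-1,-\frac32$, all creation modes of $\beta,\ga$ have
positive weight, with two exceptions of weight zero:
\begin{itemize}
\item for $P=-\frac12$, the mode $\ga_0$, which has ghost number $1$;
\item for $P=-\frac32$, the mode $\beta_0$, which has degree $1$.
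\end{itemize}

\section{BRST Complexes}

\subsection{The RNS complex}
Let $\R=\G\otimes\V$. The fields other than $b,c$ have total central
charge $26$, so we have the Virasoro BRST operator $Q_{vir}$, as in
\cite[\S3]{L}. It sends $b$ to the total Virasoro element and $c$ to
$c\partial c$. It sends a weight one primary $j$ not involving $b,c$ to
$\partial(cj)$. The RNS operator is
$$Q_{RNS}=Q_{vir}+\oi(\ga\,\psi\cdot a-b\ga^2).$$
It squares to zero and anticommutes with $\oi\eta$. As in \cite{B3},
we give $\R$ the differential $D_\R=Q_{RNS}+\oi\eta$. Elements of $\R$
are finite sums over pictures.

Weights in $\G$ are unbounded below, so filtration arguments need some
care. The next lemma supplies the necessary bounds.

\begin{lem}\label{pic}
Let $M$ be a super vector space, and let
$\mathsf D=\oi\eta+\mathsf D'+\mathsf D''$ be a differential on
$\G\otimes M$. Suppose that $\mathsf D'$ preserves the picture,
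$\mathsf D''$ lowers it by $\frac12$, and
$[\mathsf D',(c\ga^{-2})_{(-1)}]=-1$. Then for every
$P\in\frac12\ZZ$, this complex is quasi-isomorphic to a complex on
$$(\G^{sm}_P\oplus\G^{sm}_{P-1/2})\otimes M.$$
If $\mathsf D''=0$, the quasi-isomorphism is the inclusion.

Suppose a grading is preserved by $\oi\eta$, $\xi_{(-1)}$ and
$(c\ga^{-2})_{(-1)}$, and is not decreased by $\mathsf D$. Then the
same conclusion holds for the subcomplex $F^p$ of elements of grade at
least $p$.
\end{lem}

\begin{proof}
Each picture is acyclic for $\mathsf D'$. Hence the sum of the pictures
$\le P$ is a quasi-isomorphic subcomplex. On it, let $h=\xi_{(-1)}$ in
pictures $\le P-1$, and $h=0$ in the top two pictures. Since
$[\oi\eta,\xi_{(-1)}]=1$, this homotopy contracts the complex with
differential $\oi\eta$ onto the two small spaces. The operator
$h(\mathsf D'+\mathsf D'')$ raises the picture by at least $\frac12$,
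so it is locally nilpotent, and the homological perturbation lemma
applies. If $\mathsf D''=0$, the inclusion is not perturbed. All the
operators used preserve $F^p$.
\end{proof}

The lemma applies to $\R$, since $Q_{RNS}(c\ga^{-2})=-1$. Thus
$H^*(\R)$ is the usual RNS cohomology, with one copy of each sector.
For a small cocycle $v$, the relation
$D_\R\xi_{(-1)}v=v+Q_{RNS}\xi_{(-1)}v$ shows that different pictures
are identified, up to sign, by the usual picture changing operator.

Call a decreasing exhaustive filtration {\it bounded} if, in each ghost
number, weight and momentum, $H^*(F^p)=0$ for $p\gg0$. For bounded
filtrations, a filtered map which is a quasi-isomorphism on the graded
pieces is a quasi-isomorphism. Indeed, it is one on each quotient
$F^{p'}/F^p$, hence on each $F^{p'}$, hence on their union.

\subsection{The pure spinor complex}
Let $Q=\oi\lambda^\alpha d_\alpha$. By \eqref{siegel}, $Q^2=0$ on
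$\D\otimes\cE\otimes\V$. Berkovits' complex is
$$\cC=H^0(X,\D)\otimes\cE\otimes\V,$$
with differential $Q$ and with the dilation charge as ghost number.

For a complex $K$, let $\tau_{\le i}K$ be the subcomplex consisting of
all elements of degree $<i$ and the cocycles of degree $i$. Let
$\check C$ denote the \v{C}ech complex for the sixteen open sets on
which a coordinate of $S$ is nonzero. The state space of \cite{AABN} is
$$\cP=\tau_{\le3}\check C(\D)\otimes\cE\otimes\V.$$
Its differential is the sum of $Q$ and the \v{C}ech differential, and
its ghost number is charge plus \v{C}ech degree.

\subsection{The intermediate complex}
Let $\T=\G\otimes\Se\otimes\cE\otimes\V$. Give $\La,\Omega$ ghost
number and charge $1,-1$ respectively, and degree $0$. The factor
$\cE\otimes\V$ has ghost number, charge and degree $0$. Define odd
weight one primaries
$$A=\ga\,\psi\cdot\Pi,\quad B=\La d,\quad
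C=-(\La\Gamma^m\La)\psi_m\ga^{-1},\quad E=\ga^2Y,\quad F=\La q.$$
By invariance, $(\oi F)^2$ and $[\oi\eta,\oi C]$ are both multiples of
$\oi(\La\Gamma^m\La)\psi_me^{-\phi}$, and the lattice operator products
show that both are nonzero. We scale the $q_\alpha$ so that their sum
vanishes.

\begin{defn}
The differential of $\T$ is
$$D=Q_{vir}+\oi cL'+\oi(\eta-b\ga^2+A+B+C+E+F).$$
\end{defn}

\begin{lem}
$D^2=0$, and $Db$ is the Virasoro element of $\T$.
\end{lem}

\begin{proof}
The operator $Q'=Q_{vir}+\oi cL'$ is the Virasoro BRST operator of
$\T$, so $Q'^2=0$. The other terms of $D$ annihilate $b$, which gives
the second claim. Put $j=\eta+A+B+C+E+F$. Then $\oi j$ anticommutes
with $Q'$, and also with $\oi b\ga^2$, because $j$ commutes with
$\ga^2$. From $Q_{RNS}^2=0$ we get
$$[Q',\oi b\ga^2]=(\oi\ga\,\psi\cdot a)^2+\oi\ga^2L'.$$
We must show that $(\oi j)^2$ equals the right side. By \eqref{siegel}
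and our choice of scale,
\begin{align*}
(\oi A)^2&=(\oi\ga\,\psi\cdot a)^2+\tfrac12\oi\ga^2(\Pi^2-a^2),\\
[\oi B,\oi E]&=\oi\ga^2(\Omega\partial\La-d\,\partial\theta),\\
(\oi B)^2&=-[\oi A,\oi C]=\oi(\La\Gamma^m\La)\Pi_m,\\
[\oi A,\oi B]&=-[\oi E,\oi C]=-2\oi\ga\,\psi^m(\La\Gamma_m\partial\theta),\\
(\oi F)^2&=-[\oi\eta,\oi C].
\end{align*}
The first two lines add up to the required expression, by the last
identity of \eqref{siegel}. The terms in the other three lines cancel
in pairs.

The remaining brackets vanish. We have $(\oi C)^2=0$ by the Fierz
identity. The product $C(z)F(w)$ has at most a simple pole. Its residue
is an invariant pairing of $Sym^3S$ with a half-spin representation,
hence zero. In $E(z)F(w)$, the pole from $\Omega(z)\La(w)$ is cancelled
by the zero of $\ga^2(z)q_\alpha(w)$. The product $A(z)F(w)$ is regular,
since $(\pm\epsilon_a+\chi+\phi,\ \mu-\phi/2)\ge0$ for every weight
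$\mu$ of $S$. All other pairs visibly have regular products.
\end{proof}

\begin{thm}\label{rns}
There are a differential vertex algebra $\T_0$ and quasi-isomorphisms
of differential vertex algebras $\T\leftarrow\T_0\to\R$.
\end{thm}

\begin{proof}
The even derivation $\rho=\oi cY$ has square zero on the generators of
$\T$, so it is locally nilpotent and $e^\rho$ is an automorphism. Let
$D_1=D_\R+\oi\La p$. Since $Y$ is primary of weight two,
$$[D_1,\rho]=\oi(c\,\partial c\,Y-cL'-\ga^2Y),\qquad
[[D_1,\rho],\rho]=2\oi c\,\partial c\,Y,$$
and the next commutator is zero. Therefore
$e^\rho D_1e^{-\rho}=D_1+\oi(cL'+E)$, and so
\begin{gather*}
e^{-\rho}De^\rho=D_1+\oi e^{-\rho}j',\\
j'=\ga\,\psi\cdot(\Pi-a)+\La(d-p)+C+F.
\end{gather*}
Let $\cO^+\subset\cO$ be the ideal generated by $\La,\theta$. The
element $j'$ lies in $\R\otimes\cO^+$ and does not involve $b$. As
$\rho\La=c\,\partial\theta$, the element $e^{-\rho}j'$ also lies in
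$\R\otimes\cO^+$. Hence $e^{-\rho}De^\rho$ preserves the subalgebra
$\T_0=\R\otimes\cO$ and its ideal $\R\otimes\cO^+$, and it induces
$D_\R$ on the quotient $\R$. We obtain homomorphisms
$e^\rho:\T_0\to\T$ and $\T_0\to\R$.

Filter $(\T,e^{-\rho}De^\rho)$ and $\T_0$ by the number of
$\La,\theta$ minus the number of $\Omega,p$. The graded differential is
$D_1$, and the Koszul factor has cohomology $\C$. So the inclusion of
$\T_0$ and its projection to $\R$ are quasi-isomorphisms on graded
pieces.

To check boundedness, apply Lemma \ref{pic} with $P=-\frac12$. Its
hypothesis holds because the picture preserving part of $D$ sends
$c\ga^{-2}$ to $-1$, and $\rho(c\ga^{-2})=0$. In the resulting complex,
the only even creation modes of weight $\le0$ are $\ga_0$ and
$\La_{(-1)}$, and both raise ghost number. The complex is thus
finite-dimensional in each ghost number, weight and momentum, and the
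filtrations are bounded.
\end{proof}

\section{A Resolution of the Pure Spinor System}

The components of $D$ of degrees $1,0,-1,-2,-3$ are, respectively,
\begin{equation}\label{parts}
\delta=\oi(\eta-b\ga^2+C+F),\qquad \oi B,\qquad\oi A,\qquad\oi E,\qquad Q'.
\end{equation}
In particular $\delta^2=0$, and $\delta$ anticommutes with $\oi B$. The
operator $\delta$ acts on the factor
$$\B=\G\otimes\Se,$$
which we regard as a complex graded by degree. It preserves weight and
charge. It is also $\C[S]$-linear, so $\B$ localizes to a sheaf of
differential vertex algebras on $S$.

\begin{lem}\label{local}
On $S\setminus0$, the cohomology sheaf of $\B$ is concentrated in
degree $0$ and supported on $X$. It is isomorphic to $\D$, by an
isomorphism sending $\La$ to $\lambda$.
\end{lem}

\begin{proof}
Let $x$ be the component of $\La$ along the weight $-\omega$, and let
$U=\{x\ne0\}$. Translates of $U$ cover $S\setminus0$. We simplify
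$\delta$ on $\B(U)$ by automorphisms which fix the functions on $U$ and
preserve weight and degree. Nonzero constant coefficients will be
suppressed. Put
$$\kappa=-\omega-\tfrac12\phi,\qquad v_a=\omega-\epsilon_a-\tfrac12\phi,\qquad
u_a=\epsilon_a+\chi+\phi.$$

{\it Step 1.} Let $\mathfrak n\subset\mathfrak g$ be spanned by the
root vectors of weights $\epsilon_a+\epsilon_b$. Each $\La\in U$ is
uniquely $e^{\mathsf n}\La'$, where $\mathsf n\in\mathfrak n$ and
$\La'$ has only the component $x$ and components $y^a$ along the
weights $\omega-\epsilon_a$. Then $x,\mathsf n,y^a$ are coordinates on
$U$, and $X\cap U=\{y=0\}$.

View $\mathsf n$ as a combination of the currents $\psi^m\psi^n$ with
coefficients in $\C[U]$. The derivation $\oi\mathsf n$ is locally
nilpotent. Indeed, it preserves weight, while its powers move the
lattice vector $v$ so that the weight of $e^v$ tends to $+\infty$. The
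automorphism $\exp(-\oi\mathsf n)$ fixes $\eta$ and $b\ga^2$, and
replaces $\La$ by $\La'$ in $C$ and $F$. It carries $\delta$ to
$$\oint\Big(\eta+b\ga^2+xe^\kappa+\sum_ay^ae^{v_a}+\sum_axy^ae^{-u_a}\Big).$$

{\it Step 2.} The vector $\chi-\kappa$ has norm $2$, so
$\oi x^{-1}e^{\chi-\kappa}$ is locally nilpotent for the same reason.
This vector has inner product $-1$ with $\kappa$ and $-u_a$, and inner
product $1$ with $\chi$, $v_a$ and $2\chi+2\phi-\sigma$. Also
$\chi-\kappa-u_a=v_a$. The exponential of a multiple of our derivation
therefore adds a multiple of $\eta$ to $xe^\kappa$, adds a multiple of
$y^ae^{v_a}$ to $xy^ae^{-u_a}$, and fixes the other terms.

Choose the multiple so that $\eta$ cancels. Then the terms
$y^ae^{v_a}$ cancel too. Otherwise, since $(\kappa,v_a)=-1$ and
$(v_a,v_b)\ge0$, the picture $-1$ component of $\delta^2$ would be a
nontrivial combination of the independent operators
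$\oi xy^ae^{\kappa+v_a}$. With $\tilde y^a=xy^a$, we are left with
\begin{equation}\label{normal}
\oint\Big(b\ga^2+xe^\kappa+\sum_a\tilde y^ae^{-u_a}\Big).
\end{equation}

{\it Step 3.} Put $\phi'=2\chi+2\phi-\kappa$. The eight vectors
$u_1,\dots,u_5,\kappa,\phi',\sigma$ are orthogonal, with
$(\phi',\phi')=-1$ and the others of norm $1$. They span a unimodular
lattice, so they are a basis of $\Xi$. Thus $\G=\cE_5\otimes\G'$, where
$\cE_5$ is the $bc$-system generated by the $e^{\pm u_a}$, and $\G'$
belongs to the lattice spanned by $\kappa,\phi',\sigma$. Note that
$\G'$ is again a bosonized ghost system, with $\eta'=e^\kappa$ and
$\ga'=e^{\kappa+\phi'}=\ga^2$.

Since $U\cong\C^*\times\C^{15}$ has no third de Rham cohomology, it has
only one algebra of chiral differential operators up to isomorphism
\cite{GMS}. In the coordinates $x,\mathsf n,\tilde y$ we may therefore
write
$$\Se(U)\cong\Se_x\otimes\Se_{\mathsf n}\otimes\Se_{\tilde y},$$
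where $\Se_x$ is the $\beta\ga$-system with $x$ inverted. Recall that
$\Se_x$ is the sum of the Fock modules of a rank two Heisenberg algebra
over the multiples of an isotropic vector $\mathbf c$, with
$x=e^{\mathbf c}$. The vector $\mathbf h=\kappa+\phi'$ is isotropic as
well. Hence
$$v\mapsto v-(\mathbf h,v)\mathbf c+(\mathbf c,v)\mathbf h$$
is an isometry, and it lifts to an automorphism of $\G'\otimes\Se_x$
fixing $x$. It sends $xe^\kappa$ to $\pm e^\kappa$ and $b\ga^2$ to
$\pm b\ga^2$.

Now \eqref{normal} has become the sum of the Koszul differential on
$\Se_{\tilde y}\otimes\cE_5$ and the differential $\oi(\eta'+b\ga')$ on
$\G'$. By the proof of Lemma \ref{pic}, the latter complex is
quasi-isomorphic to its small space of picture $0$. This is the Koszul
complex of rank one. So both factors have cohomology $\C$, and
$$H^*(\B(U))\cong\Se_x\otimes\Se_{\mathsf n},$$
in degree $0$. The cohomology sheaf is thus a sheaf of chiral
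differential operators on $X$.

Finally, the diagonal $\mathfrak g$-currents of $\Se\otimes\G$ and the
charge current $\Omega\La+\mathbf n$ are $\delta$-closed, and they
commute with each other. Their levels are $-4+1=-3$ and $-16+12=-4$.
Lemma \ref{unique} completes the proof.
\end{proof}

\begin{thm}\label{global}
$H^i(\B)=0$ unless $0\le i\le3$. For $0\le i\le 3$, restriction to
$S\setminus0$ is an isomorphism $H^i(\B)\cong H^i(X,\D)$.
\end{thm}

\begin{proof}
Since $\Se$ is free over $\C[S]$, its local cohomology at the origin is
a single module $\Se^+$, in degree $16$. This module is generated by
$\prod_\alpha(\La^\alpha)^{-1}$, which has weight $0$ and charge $-16$.
It is a spectral flow of $\Se$. That is, there is a linear isomorphism
$\Se\to\Se^+$ sending $1$ to this generator, under which $\La(z)$ and
$\Omega(z)$ pull back to $z\La(z)$ and $z^{-1}\Omega(z)$.

On $\G$, translation by the lattice vector $\mathbf n$ pulls $e^v(z)$
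back to $z^{(\mathbf n,v)}e^v(z)$. Let
$\Phi:\B\to\G\otimes\Se^+$ be the tensor product of these two maps.
Every term in the current defining $\delta$ has charge zero, so $\Phi$
commutes with $\delta$. The vector $e^{\mathbf n}$ has degree $-8$,
charge $12$ and weight $2$. Hence $\Phi$ acts on the triple (degree,
charge, weight) by
$$(i,n,h)\mapsto(i-8,\ n-4,\ h+n+2).$$
By Lemma \ref{local}, the cohomology of $\check C(\B)$ is $H^*(X,\D)$.
The local cohomology sequence therefore reads
\begin{equation}\label{les}
H^{i-1}(X,\D)\to\Phi H^{i-8}(\B)\to H^i(\B)\to H^i(X,\D)\to\Phi H^{i-7}(\B).
\end{equation}
The groups $H^i(X,\D)$ vanish unless $0\le i\le10$. So for $i<0$ and
for $i\ge12$, we have isomorphisms between the pieces of given charge
and weight,
$$H^{i-8}(\B)_{n,\,h}\cong H^i(\B)_{n-4,\,h+n+2}.$$

Starting from any degree $i<0$, we can iterate these isomorphisms
downward indefinitely. Starting from any degree $i\ge4$, we can iterate
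them upward. In both cases $|n|\to\infty$, while $h+n(n+8)/8$ stays
constant, so $h\to-\infty$. But the weights of $H^*(\B)$ are bounded
below, by Lemma \ref{pic} with $P=-\frac12$. This proves the vanishing,
and \eqref{les} then gives the second assertion.
\end{proof}

By \eqref{parts}, the space
$$\T_{\le0}=\tau_{\le0}\B\otimes\cE\otimes\V$$
is a differential vertex subalgebra of $\T$. The projection
$\tau_{\le0}\B\to H^0(\B)=H^0(X,\D)$ induces a homomorphism
$\T_{\le0}\to\cC$. It commutes with the differentials, because
$\oi B$ becomes $Q$ and the terms of negative degree become zero.

\begin{thm}\label{ps}
The map $\T_{\le0}\to\cC$ is a quasi-isomorphism. The inclusion
$\T_{\le0}\subset\T$ is quasi-isomorphic to $\cC\subset\cP$. At level
zero it is a quasi-isomorphism.
\end{thm}

\begin{proof}
Consider the maps
$$K_1=\B\ \longrightarrow\ K_2=\check C(\B)\ \longleftarrow\
K_3=\check C(\tau_{\le0}\B)\ \longrightarrow\ K_4=\check C(\D),$$
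where the \v{C}ech degree is included in the degree. They respect all
operator products, formed with the cup product. By Lemma \ref{local}
and Theorem \ref{global}, they become quasi-isomorphisms after applying
$\tau_{\le3}$ or $\tau_{\le0}$. The inclusion $\tau_{\le3}\B\to\B$ is a
quasi-isomorphism as well.

Tensor these complexes with $\cE\otimes\V$, and add to the differential
the terms of \eqref{parts} of degree $\le0$. For $K_4$, add $Q$. The
truncations remain subcomplexes, and the maps remain chain maps. Filter
by charge. The added terms raise the charge, so the maps which were
quasi-isomorphisms are now quasi-isomorphisms on the graded pieces.

It remains to check boundedness. In ghost number $g$, the subcomplex
$F^p$ lies in degrees $\le g-p$. For $p\gg g$ it is therefore zero in
the case of $K_4$, and is unaffected by any of the truncations. So it
suffices to treat $\B(U)\otimes\cE\otimes\V$, where $U$ is $S$ or an
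intersection of our open sets. Apply Lemma \ref{pic} with $P=-1$. In
the resulting complex, at fixed weight and momentum, only finitely many
states of $\G$ occur, apart from powers of $\beta_0$. Since $\beta_0$
has degree $1$, the degree is bounded below. Hence $F^p$ vanishes there
in ghost number $g$ for $p\gg0$.

The truncations $\tau_{\le0}$ now give the first assertion, and the
truncations $\tau_{\le3}$ connect $\T$ to $\cP$ compatibly with it.
Finally, the level zero part of $\cP$ involves only the weight zero
part $\cO_X$ of $\D$, and $H^i(X,\cO_X)=0$ for $i=1,2,3$. So
$\cC\subset\cP$ is a quasi-isomorphism at level zero.
\end{proof}

\section{Algebraic Structure and Amplitudes}

Although $\cP$ is not closed under products, Theorem \ref{ps} replaces
it by the vertex algebra $\T$, through truncations of maps that respect
products. Moreover, $\T$ has a field $b$ with $Db$ equal to the
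Virasoro element and $b(z)b(w)\sim0$. For momenta in an even lattice,
the construction of \cite{LZ2} therefore applies to both $\T$ and $\R$.
It gives the dot product $u_{(-1)}v$, the bracket
$(-1)^{|u|}(b_{(0)}u)_{(0)}v$, and the operator $b_{(1)}$, where $|u|$
is the parity.

\begin{proof}[Proof of Theorem \ref{main}]
Theorems \ref{rns} and \ref{ps} give \eqref{zigzag} and the comparison
with $\cP$. The maps in \eqref{zigzag} are equivariant by construction,
and they preserve dot products. For the other two operations, note that
$e^{-\rho}b=b\pm Y$. For $m\ge0$, the mode $Y_{(m)}$ preserves $\cO$
and maps it into $\cO^+$. Hence $(e^{-\rho}b)_{(m)}$ preserves $\T_0$
and induces $b_{(m)}$ on $\R$. The isomorphism
$H^*(\T)\cong H^*(\R)$ thus preserves the bracket and $b_{(1)}$.
\end{proof}

For the lattice $II_{9,1}$, the bracket on $H^1(\R)$ is the one from
which Scheithauer constructs the fake monster superalgebra \cite{Sch}.

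\subsection{Vertex operators}
Let $\A$ be any of the five algebras in \eqref{zigzag}, and write $D$
for its differential.

\begin{defn}
A {\it vertex operator} of momentum $k$ is a pair $(v,u)$ of elements
of $\A$ of momentum $k$, with weights $0,1$ and ghost numbers $1,0$,
such that $Dv=0$ and $Du=\partial v$. Let $\VV_k(\A)$ be the space of
such pairs modulo those of the form $(Dv',\partial v'+Du')$.
\end{defn}

These are the usual unintegrated and integrated vertex operators. The
space $\VV_k(\A)$ is a cohomology group of the cone of $\partial$, so
quasi-isomorphisms act bijectively on it. Thus \eqref{zigzag} gives a
map
$$f:\VV_k(\cC)\to\VV_k(\R).$$
Since $[D_\R,b_{(1)}]=L_0$, the cohomology of $\R$ lies in weight zero.
Hence $\VV_k(\R)$ is the space $H^1(\R)_k$ of physical RNS states.

We recall the RNS no-ghost theorem \cite{LZ1}\cite{FK}. For $k\neq0$,
the space $H^1(\R)_k$ vanishes unless $k^2=-2n$ with $n\in\ZZ_{\ge0}$.
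In that case its dimension is the coefficient of $t^n$ in
\begin{equation}\label{count}
16\prod_{m\ge1}\Big(\frac{1+t^m}{1-t^m}\Big)^8 .
\end{equation}
The theorem is usually stated for real momenta, and extends to complex
ones by $G$-equivariance.

\begin{lem}\label{onto}
The map $f$ is surjective for every $k\ne0$.
\end{lem}

\begin{proof}
First let $k^2=0$. By Theorem \ref{ps}, every class in $H^1(\R)_k$
comes from a level zero cocycle $v\in\cC$. Every such $v$ has a partner
$u\in\cC$ with $Qu=\partial v$, namely the massless integrated vertex
operator of \cite{B1}. So $f$ is onto.

Next, let $(v',u')$ be a vertex operator of momentum $k'$, with
$k\cdot k'\in\ZZ$. Then $\oi u'$ supercommutes with $D$ and $\partial$,
so it maps $\VV_k$ to $\VV_{k+k'}$. This map depends only on the class
of $(v',u')$, and is compatible with homomorphisms. The image of $f$ is
therefore stable under all such maps defined by massless RNS states.

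We finish with the DDF construction \cite{DDF}. Let $k^2=-2n<0$. Choose
a null vector $\ell$ with $\ell\cdot k=1$, and put $k_0=k+n\ell$, so
that $k_0^2=0$. For $m\ne0$, consider the operators of massless states
$$A^\epsilon_m=\oi(\psi\cdot a)_{(0)}(\epsilon\cdot\psi\,e^{m\ell}),\qquad
S^w_m=\oi w^\alpha q_\alpha e^{m\ell}.$$
Here $\epsilon$ is orthogonal to $\ell$ and $k_0$, and $w$ lies in the
kernel of $\ell\cdot\Gamma$. Each ranges over a space of dimension $8$.
On the second space, $w\Gamma w'=\langle w,w'\rangle\ell$ for a
nondegenerate symmetric form $\langle\,,\rangle$.

These operators act on $\bigoplus_{r\in\ZZ}H^1(\R)_{k_0+r\ell}$. Their
operator products give
$$[A_m^\epsilon,A_{m'}^{\epsilon'}]=m\,(\epsilon\cdot\epsilon')\,\delta_{m+m',0},
\qquad[A_m^\epsilon,S_{m'}^w]=0,$$
and show that $[S^w_m,S^{w'}_{m'}]$ is a nonzero multiple of
$\langle w,w'\rangle\oi\ell\cdot\psi\,e^{-\phi}e^{(m+m')\ell}$. Applying
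$D_\R$ to $\ell\cdot\psi\,\ga^{-1}e^{(m+m')\ell}$ shows that the last
integral is homotopic to $\pm\oi(\ell\cdot a)e^{(m+m')\ell}$, which
equals $\pm\delta_{m+m',0}$.

So we have eight bosonic and eight fermionic families of oscillators.
Those with $m>0$ annihilate the $16$-dimensional space $H^1(\R)_{k_0}$,
since $(k_0+m\ell)^2>0$. Hence this space generates a Fock space with
character \eqref{count}. The Fock space lies in the image of $f$, and
by dimension it contains all of $H^1(\R)_k$.
\end{proof}

\subsection{Tree amplitudes}
A {\it trace} on $\A$ is a linear functional $\tau$ which is supported
in momentum $0$, weight $0$ and ghost number $3$, and which vanishes on
coboundaries. The corresponding cohomology group of $\cC$ is
one-dimensional. It is spanned by a class of the form
$\lambda^3\theta^5$, and the pure spinor trace takes the value $1$ on
this class \cite{B1}\cite{B6}. By the level zero statement of Theorem
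\ref{ps}, all five algebras in \eqref{zigzag} have the same
one-dimensional group. We choose on each a trace which induces the same
functional on it.

Let $(v_i,u_i)$, for $1\le i\le N$, be vertex operators whose momenta
$k_i$ add up to zero. Fix distinct points $z_1,z_2,z_3$. The {\it
tree-level integrand} is
$$\varpi=\tau\big(\mathbf v_1(z_1)\cdots\mathbf v_N(z_N)1\big),\qquad
\mathbf v_i(z)=v_i(z)+\mathrm dz\,u_i(z),$$
where $\mathrm dz$ is odd. Counting ghost number, this is up to sign
the familiar expression
$$\langle v_1v_2v_3u_4\cdots u_N\rangle\,\mathrm dz_4\cdots \mathrm dz_N.$$
By locality and homogeneity, $\varpi$ is
$\prod_{i<j}(z_i-z_j)^{k_i\cdot k_j}$ times a rational form with poles
only on the diagonals. We call it {\it exact} if it is the differential
of a form of the same type.

\begin{lem}\label{inv}
Modulo exact forms, $\varpi$ depends only on the classes of the
$(v_i,u_i)$ in $\VV_{k_i}(\A)$ and on the functional which $\tau$
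induces on cohomology.
\end{lem}

\begin{proof}
Each $\mathbf v_i$ is closed for $D+\mathrm d$. Changing $(v_i,u_i)$
within its class changes $\mathbf v_i$ by $(D+\mathrm d)\mathbf w$ for
some $\mathbf w$. Since $\tau D=0$, this changes $\varpi$ by
$\pm\mathrm d\,\tau(\mathbf v_1\cdots\mathbf w\cdots\mathbf v_N1)$. Two
traces which agree on cocycles differ by $\tau'D$, for a functional
$\tau'$ supported in weight and momentum zero. Their integrands differ
by $\pm\mathrm d\,\tau'(\mathbf v_1\cdots\mathbf v_N1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{amp}]
The first assertion is Lemma \ref{onto}. For the second, let
$g:\A'\to\A$ be one of the maps in \eqref{zigzag}. The integrand in
$\A$ of the images of given vertex operators equals their integrand in
$\A'$ for the trace $\tau g$. By Lemma \ref{inv}, the class of $\varpi$
is therefore the same in all five algebras.

It remains to identify the integrand in $\R$ with the usual RNS
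integrand. By multilinearity, we may assume that each state is of
Neveu-Schwarz or Ramond type. The one-dimensional cohomology group
above lies in the Neveu-Schwarz sector, so we may take $\tau$ to be
supported there. If the number of Ramond states is odd, both integrands
vanish.

Otherwise, Lemma \ref{pic} lets us represent the vertex operators in
small spaces, with any admissible choice of pictures adding up to $-2$.
Their product then lies in $\G^{sm}_{-2}\otimes\pi_0$. On this
subcomplex, $\tau$ and the usual RNS vacuum expectation value are both
traces for $Q_{RNS}$, and both are nonzero on the one-dimensional
cohomology group. They agree on that group once the overall
normalization of the RNS expectation value is fixed. The second part of
the proof of Lemma \ref{inv} shows that the two integrands differ by an
exact form.
\end{proof}

\begin{cor}
The pure spinor and RNS integrands have the same integral over every
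twisted cycle. In particular, the two theories have the same open
string tree amplitudes, defined as usual by analytic continuation in
the momenta, for all external states.
\end{cor}

\end{document}
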